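\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\Nb}{{\mathbb N}}
\newcommand{\Pb}{{\mathbb P}}
\newcommand{\Rb}{{\mathbb R}}
\newcommand{\Tb}{{\mathbb T}}
\newcommand{\Zb}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\allowdisplaybreaks

\begin{document}

\title[Expansive algebraic actions of free groups]{Bernoullicity for expansive algebraic actions of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every expansive principal algebraic action of a free group becomes Bernoulli when multiplied by a Bernoulli action of arbitrarily small entropy, and that the product of any two nontrivial such actions is Bernoulli. In particular, the expansive action defined by a reducible element of the integral group ring is Bernoulli. It also follows that Rokhlin entropy and sofic entropy agree for all expansive principal algebraic actions of free groups.
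\end{abstract}


\maketitle

\section{Introduction}

Katznelson proved that ergodic toral automorphisms are Bernoulli \cite{Kat71}, so that by Ornstein's theorem \cite{Orn70} they are classified up to measure conjugacy by their entropy. The same was later found to be true of all ergodic automorphisms of compact groups, and of algebraic $\Zb^d$-actions with completely positive entropy \cite{RudSch95}. These results are obtained by verifying one of Ornstein's criteria for Bernoullicity, and so they depend in the end on the Rokhlin lemma and hence on the amenability of the acting group.

Entropy itself is no longer tied to amenability. Bowen defined it for actions of sofic groups in the presence of a generator \cite{Bow10}, and the generator was dispensed with by Kerr and Li \cite{KerLi11} and, in terms of finite partitions, by Kerr \cite{Ker13}. The main class of actions for which it has been computed is the algebraic one. Given a countable group $G$ and an $f\in M_n(\Zb G)$, let $X_f$ be the group of all $x\in(\Tb^n)^G$ which satisfy the convolution equation $fx=0$, with Haar measure and the action by right translation. We call these actions principal, whatever the value of $n$. The action is expansive exactly when $f$ is invertible in $M_n(\ell^1(G))$ \cite{DenSch07,ChuLi15}, and then for sofic $G$ its entropy is the logarithm of the Fuglede-Kadison determinant $\Det f$ \cite{Bow11,KerLi11,Hay16}.

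Much less is known about whether this number determines the action. It is easy to see that an expansive $X_f$ is a factor, and even a direct factor, of a Bernoulli action of infinite entropy. Over a nonamenable group, however, a factor of a Bernoulli action need not be Bernoulli \cite{Pop06}, and the corresponding problem for direct factors, posed by Austin \cite{Aus16}, is open. Lind and Schmidt found an explicit isomorphism between a connected principal action of the free group $F_2$ and the Bernoulli $3$-shift \cite{LinSch22}, and put forward the expectation that expansive principal actions are always Bernoulli. Hayes proved this for a class of diagonally dominant $f$ over left-orderable groups \cite{Hay21}. In these examples $f$ is triangular with respect to an order on the group, and its diagonal coefficient is the cardinality of the base. For general $f$ even the Rokhlin entropy, that is, the infimum of the Shannon entropies of generating partitions, has been unknown \cite{Bow18}.

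The aim of this paper is to prove isomorphism theorems which apply to every expansive principal action of a free group. Writing $B_t$ for the Bernoulli action with base entropy $t$, we show in Theorem~\ref{T-small} that
\[
X_f\times B_t\cong B_{\log\Det f+t}\qquad\text{for every }t>0 .
\]
It follows that the Rokhlin entropy of $X_f$ is $\log\Det f$ (Corollary~\ref{C-Rokhlin}). We then show in Theorem~\ref{T-product} that $X_f\times X_g$ is Bernoulli whenever $X_f$ and $X_g$ are expansive and nontrivial. Consequently an expansive $X_f$ is itself Bernoulli as soon as $f$ is a product of two nonunits. This confirms the expectation of Lind and Schmidt for all reducible $f$ over free groups, for instance for every nonunit of the form $g^*g$, $g^2$, or $2g$. We do not settle the irreducible case. There our argument leaves an arbitrarily small Bernoulli factor, or alternatively a second copy of $X_f$, which we are unable to cancel.

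In place of the Rokhlin lemma for $G$ we use the fact that the equation $fx=0$ makes sense on any set carrying a tuple of permutations, and that it remains uniformly well conditioned there. We rewire the Cayley graph, a few edges at a time, until it has become a union of finite graphs. Each step is realized by an exact isomorphism which borrows a small amount of independent randomness and then returns it. As long as the graphs have few short cycles the determinant hardly moves, so that one small reserve of randomness serves for all of the steps. A single step is carried out in Section~\ref{S-switch} by means of a rounding lemma from Section~\ref{S-rounding}, and the rewiring in Section~\ref{S-finite}. In Section~\ref{S-products} we show that in a product each factor can supply the reserve for the other.

The rounding is an infinite-dimensional form of Babai's nearest plane algorithm \cite{Bab86}, and is related to the use of orders in \cite{LinSch22,Hay21}. The edge switchings are those familiar from the theory of random regular graphs, the recycling of randomness goes back to the finitary codes of Keane and Smorodinsky \cite{KeaSmo79}, and the idea of markers which are unaffected by the changes they govern is also found in Seward's isomorphism theorem \cite{Sew22}.

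\section{Independent extensions and triangular rounding}\label{S-rounding}

Throughout the paper $G$ is the free group on $s_1,\dots,s_r$, where $2\le r<\infty$. Actions are measure-preserving actions of $G$ on standard probability spaces, and we denote an action by its underlying space and the measure by $\mu$. For $0<t<\infty$ the Bernoulli action $B_t$ is determined up to isomorphism by its base entropy $t$ \cite{Orn70,Ste75}, and we let $B_0$ be the trivial action. Thus $\prod_i B_{t_i}\cong B_t$ whenever $t=\sum_i t_i<\infty$.

The following lemma is our only use of Ornstein theory.

\begin{lemma}\label{L-independent}
Let $W$ be a free ergodic action. Let $W'$ be an extension which is generated over $W$ by a countably valued function $\xi$ whose translates $\xi\circ g$ are conditionally independent given $W$. If $t=H(\xi\,|\,W)$ is finite then $W'\cong W\times B_t$ as extensions of $W$.
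\end{lemma}

\begin{proof}
Note that $W'$ is ergodic, being a factor of $W\times[0,1]^G$. Suppose first that $\xi$ takes finitely many values. The full group of the orbit relation of $W$ contains an ergodic transformation $T$ \cite[Section 3]{Kec10}, which by Dye's theorem we may take to have zero entropy. Lift $T$ to $W'$. The process $(\xi\circ T^j)_{j\in\Zb}$ is conditionally independent given $W$, and so it is very weak Bernoulli relative to $W$. Thouvenot's relative isomorphism theorem \cite{Tho75,Kie84} says that such a process is relatively Bernoulli. That is, there is a function $\xi'$ of entropy $t$ such that $(\xi'\circ T^j)_j$ is i.i.d.\ and independent of $W$, and generates together with $W$ the same $\sigma$-algebra as $(\xi\circ T^j)_j$ does.

Each $G$-orbit is a disjoint union of $T$-orbits. Given $W$, the values of $\xi$ on different $T$-orbits are independent, and on each $T$-orbit the values of $\xi$ and $\xi'$ determine one another. Hence the translates $\xi'\circ g$ are i.i.d., are independent of $W$, and generate $W'$ over $W$.

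If $\xi$ takes values in $\Nb$ then we adjoin the indicator functions of the sets $\{\xi=1\},\{\xi=2\},\dots$ one at a time. Each step is an extension of the above type, and the conditional entropies sum to $t$.
\end{proof}

On $\Rb^d$ we use the supremum norm $|\cdot|$, and on $d\times d$ matrices the associated operator norm. Integer parts $\lfloor\cdot\rfloor$ are taken coordinatewise. Let $W$ be a free ergodic action and $S\subseteq W$ a measurable set, and suppose that the following are given measurably:
\begin{enumerate}
\item[(a)] a linear order on the intersection of $S$ with each orbit,
\item[(b)] a matrix $\Delta_b\in GL_d(\Rb)$ and a vector $\theta_b\in\Rb^d$ for each $b\in S$,
\item[(c)] a $d\times d$ matrix $v(b,b')$ for each pair $b,b'\in S$ in the same orbit, which is zero unless $b'<b$.
\end{enumerate}
We form the extension of $W$ in which independent uniformly distributed vectors $r_b\in[0,1)^d$ are attached to the points of $S$ in each orbit. On each orbit we consider the system of equations
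\begin{equation}\label{E-round}
n_b=\lfloor\Delta_b r_b+\theta_b+(vn)_b\rfloor ,\qquad\text{where }(vn)_b=\sum_{b'}v(b,b')n_{b'} ,
\end{equation}
in the unknowns $n_b\in\Zb^d$. The order need not be well founded. For a bounded family $n$ we write $P_b$ for the set of $r\in[0,1)^d$ such that $\lfloor\Delta_b r+\theta_b+(vn)_b\rfloor=n_b$.

\begin{lemma}\label{L-rounding}
For all $d\in\Nb$ and $C\ge1$ there are $\eta>0$ and $C'>0$ with the following property. Suppose that $\|\Delta_b\|$, $\|\Delta_b^{-1}\|$, and $|\theta_b|$ are at most $C$, and that $\sum_{b'}\|v(b,b')\|\le\eta$, for all $b\in S$. Then almost surely \eqref{E-round} has a unique bounded solution $n$. If $E$ is the factor generated by $W$ and $n$, then there are $s,t\le C'\mu(S)$ such that
\[
W\times B_t\cong E\times B_s\qquad\text{and}\qquad t-s=-\int_S\log\vol(P_b)\,d\mu ,
\]
where the integral includes the expectation over the vectors $r_b$.
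\end{lemma}

\begin{proof}
Let $\cH$ be the set of points of $\Rb^d$ having an integer coordinate. There is a $C_1$, depending only on $d$ and $C$, such that
\begin{equation}\label{E-anti}
\Pb\big(\dist(\Delta_b r_b+\varphi,\cH)\le\eps\big)\le C_1\eps
\end{equation}
for all $\varphi\in\Rb^d$ and $\eps>0$. Set $M=4C+2$ and $C_2=4M(C+1)$, and take $\eta\le1/2$ such that $C_1C_2\eta\le1/2$. Then every bounded solution satisfies $|n_b|\le M$ for all $b$. We work in a fixed orbit. All of our constructions will be canonical, and hence equivariant.

Set $n^0=0$ and $n^{j+1}_b=\lfloor\Delta_b r_b+\theta_b+(vn^j)_b\rfloor$. Then $|n_b^j|\le M$, and $n^j_b$ depends only on the $r_{b'}$ with $b'\le b$. Thus $(vn^j)_b$ and $(vn^{j-1})_b$ are jointly independent of $r_b$, and \eqref{E-anti} gives
\[
\Pb(n^{j+1}_b\ne n^j_b)\le 2MC_1\eta\,\sup_{b'}\Pb(n^j_{b'}\ne n^{j-1}_{b'}) .
\]
Therefore $n^j$ almost surely converges pointwise to a family $n$. The vector $\varphi_b=\theta_b+(vn)_b$ depends only on the $r_{b'}$ with $b'<b$, and so the margin
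\[
m_b=\dist(\Delta_b r_b+\varphi_b,\cH)
\]
is almost surely positive. It follows that $n$ solves \eqref{E-round}.

We claim that almost surely there is no nonempty set $U$ such that
\begin{equation}\label{E-bootstrap}
m_b\le C_2\sum_{b'\in U}\|v(b,b')\|\qquad\text{for all }b\in U .
\end{equation}
Let $V_0$ consist of all the $b$, and let $V_{j+1}$ be the set of $b$ for which $m_b\le C_2\sum_{b'\in V_j}\|v(b,b')\|$. A set satisfying \eqref{E-bootstrap} is contained in every $V_j$. The event $b\in V_j$ depends only on the $r_{b'}$ with $b'\le b$, and so by \eqref{E-anti} and induction its probability is at most $2^{-j}$. This proves the claim. The set on which a second bounded solution differs from $n$ satisfies \eqref{E-bootstrap}, and so we obtain uniqueness.

Next we observe that, given $E$, the $r_b$ are independent and uniformly distributed on the sets $P_b$. Indeed, let $F$ be a finite set of indices and condition on the $r_b$ with $b\notin F$. If $n$ is the solution for one value of $(r_b)_{b\in F}$, then it is a solution for exactly those values which lie in $\prod_{b\in F}P_b$. These product sets almost surely have nonempty interior since the margins are positive, and by uniqueness those belonging to different solutions have null intersection. They thus form a countable partition modulo null sets, from which the assertion follows.

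Call a half-open dyadic cube $Q\subseteq[0,1)^d$ of side $2^{-j}$ \emph{safe} for $b$ if $\dist(\Delta_bQ+\varphi_b,\cH)\ge2^{-j}$. Let $Q_b$ be the largest safe cube containing $r_b$, and let $2^{-\ell_b}$ be its side. The cube of side $2^{-j}$ containing $r_b$ is safe if $(C+1)2^{-j}\le m_b$, and so
\begin{equation}\label{E-side}
2^{-\ell_b}\ge\frac{m_b}{2(C+1)} .
\end{equation}
By \eqref{E-anti} the expectation of $\ell_b$ is bounded in terms of $d$ and $C$. Thus
\[
t=d\log2\int_S\ell_b\,d\mu
\]
is at most $C'\mu(S)$ for a suitable $C'$. Let $E'$ be the factor generated by $E$ and the cubes $Q_b$. Given $E$, these cubes are independent, and each possible value $Q$ of $Q_b$ is contained in $P_b$ and has probability $\vol(Q)/\vol(P_b)$. By Lemma~\ref{L-independent} we have $E'\cong E\times B_s$ with $s=t+\int_S\log\vol(P_b)\,d\mu\le t$.

It remains to show that $E'\cong W\times B_t$, which we do by revealing the cubes $Q_b$ in rounds. Let $\cF_0$ be the $\sigma$-algebra of $W$ and set $Q^0_b=[0,1)^d$. Suppose that we have defined $\cF_i$ and $\cF_i$-measurable dyadic cubes $Q^i_b\supseteq Q_b$ such that, given $\cF_i$, the $r_b$ are independent and uniform on the $Q^i_b$. If the conditional probability given $\cF_i$ that $Q^i_b$ is safe for $b$ is zero, then we let $Q^{i+1}_b$ be the dyadic cube of half the side which contains $r_b$. Otherwise we set $Q^{i+1}_b=Q^i_b$. Let $\cF_{i+1}$ be generated by $\cF_i$ and the new cubes. The inductive hypotheses are preserved, each $\cF_i$ is measurable with respect to $E'$, and Lemma~\ref{L-independent} applies to each round.

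Let $U_i$ be the set of $b$ for which the conditional distribution of $n_b$ given $\cF_i$ is not a point mass. These sets decrease, and we write $U$ for their intersection. Under the conditional measure, $\varphi_b$ ranges over a set of diameter at most $\eps^i_b=2M\sum_{b'\in U_i}\|v(b,b')\|$. The cube at $b$ is subdivided only finitely many times, so that for all large $i$ it is safe with positive conditional probability. If for such an $i$ the number $\eps^i_b$ is less than the side of $Q^i_b$, then $\Delta_br_b+\varphi_b$ is confined to a connected set which misses $\cH$, and so $b\notin U_i$. For $b\in U$ we therefore have $2^{-\ell_b}\le\eps^i_b$ for all large $i$. Letting $i\to\infty$ and using \eqref{E-side}, we see that $U$ satisfies \eqref{E-bootstrap}, and so $U$ is empty.

Thus $n$ is measurable with respect to $\bigvee_i\cF_i$. Given this $\sigma$-algebra the $r_b$ are still independent and uniform on the cubes revealed so far, and it is now known which cubes are safe. A second infinite sequence of rounds then reveals exactly the $Q_b$, and so generates $E'$. Each subdivision contributes entropy $d\log2$, and there are $\ell_b$ subdivisions at $b$ in all. Hence $E'\cong W\times B_t$.
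\end{proof}

\section{Switching edges}\label{S-switch}

We let $M_n(\ell^1(G))$ act on bounded functions $x:G\to\Rb^n$ by $(fx)(g)=\sum_sf_sx(s^{-1}g)$, and we write $\|f\|_1$ for the sum of the absolute values of all the coefficients of $f$. When $f\in M_n(\Zb G)$ the same formula acts on $(\Tb^n)^G$, and $G$ acts on the kernel $X_f$ by $(hx)(g)=x(gh)$. For this section and the next we fix an $f\in M_n(\Zb G)$ which is invertible in $M_n(\ell^1(G))$.

By Higman's linearization we may assume that
\begin{equation}\label{E-linear}
f=f_0+f_1s_1+\dots+f_rs_r\qquad\text{with }f_0,\dots,f_r\in M_n(\Zb) .
\end{equation}
To see this, take a finite set of reduced words which contains $e$ and the support of $f$ and is closed under deleting the first letter, and introduce an unknown $x_w$ for each of its elements $w$. Impose the equation $\sum_wf_wx_w=0$ along with $x_w=s_ix_{w'}$ when $w=s_iw'$ is reduced and $s_ix_w=x_{w'}$ when $w=s_i^{-1}w'$ is reduced. The matrix of this system has the form \eqref{E-linear}. After the unipotent substitution which replaces $x_w$ by $x_w-wx_e$ for $w\ne e$, it becomes block triangular with one diagonal block equal to $f$ and the others equal to group elements. It is thus invertible over $\ell^1(G)$, and it has the same determinant and defines the same action as $f$.

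Fix a nontrivial Bernoulli action $Z$, with orbit relation $\cR$ and full group $[\cR]$. By a \emph{kernel} we mean a measurable map $k:\cR\to M_n(\Rb)$ for which the absolute row and column sums of the associated matrices on the sets $Gz\times\{1,\dots,n\}$ are essentially bounded. With the least such bound as the norm $\|k\|$, the kernels form a Banach algebra which acts on the bounded $\Rb^n$-valued functions on each orbit. It is contained in the $n\times n$ matrices over the von Neumann algebra of $\cR$, whose trace $\tr$ sends $k$ to the integral of the trace of $k(z,z)$. The Fuglede-Kadison determinant $\Det k=\exp\tr\log|k|$ is multiplicative on invertible elements and satisfies $\Det e^x=e^{\operatorname{Re}\tr x}$ \cite{FugKad52}.

Let $T=(T_1,\dots,T_r)$ be a tuple in $[\cR]$. Since $G$ is free, there is a $^*$-homomorphism $\pi_T$ from $M_n(\ell^1(G))$ to the algebra of kernels which sends $s_i$ to the operator $x\mapsto x\circ T_i$, and we have $\|\pi_T(\cdot)\|\le\|\cdot\|_1$. The kernel $k_T=\pi_T(f)$ is given by
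\[
(k_Tx)(y)=f_0x(y)+\sum_{i=1}^rf_ix(T_iy) ,
\]
and it is invertible with $\|k_T^{-1}\|\le\|f^{-1}\|_1$. Set $h(T)=\log\Det k_T$.

Write $X(T)$ for the space of pairs $(z,x)$ where $z\in Z$ and $x:Gz\to\Tb^n$ satisfies $k_Tx=0$. We equip it with Haar measure on each fibre and the action $g(z,x)=(gz,x)$. This action is free. It is also ergodic, because it is the image of $Z\times(\Tb^n)^G$ under the map
\begin{equation}\label{E-factor}
w\mapsto w-k_T^{-1}\{k_Tw\} ,
\end{equation}
where $\{\cdot\}$ denotes the lift to $[0,1)^n$. Indeed this map commutes with translation by the fibre of $X(T)$, and so it sends Haar measure to Haar measure. For the \emph{standard tuple}, defined by $T_iz=s_i^{-1}z$, we have $X(T)=Z\times X_f$ and $h(T)=\log\Det f$.

Let $\iota\in[\cR]$ be an involution. A tuple $T'$ which is obtained from $T$ by replacing one entry $T_i$ with $T_i\iota$ will be called a \emph{switching} of $T$ along $\iota$. We refer to the sets $\{y,\iota y\}$ with $\iota y\neq y$ as \emph{pairs}, and we say that the switching is \emph{$L$-separated} if distinct pairs are at distance greater than $L$ in the graph generated by $T$.

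\begin{lemma}\label{L-switch}
There are $L\in\Nb$ and $C''>0$, depending only on $f$, such that if $T'$ is an $L$-separated switching of $T$ along $\iota$ then
\[
X(T)\times B_s\cong X(T')\times B_{s'}
\]
for some $s,s'\le C''\mu(\supp\iota)$ with $s-s'=h(T')-h(T)$.
\end{lemma}

\begin{proof}
Write $k_0=k_T$ and $k_1=k_{T'}$. We regard a function from $\supp\iota$ to $\Rb^n$ as a family of vectors in $\Rb^d$, with $d=2n$, indexed by the pairs. Choosing a point in each pair identifies the set of pairs with a measurable set $S\subseteq Z$, which we order by means of an injective Borel map into $\Rb$.

The rows of $k_0$ and $k_1$ agree outside of $\supp\iota$. Thus $k_1k_0^{-1}$ and its inverse agree with the identity in these rows, and the compression $m$ of $k_1k_0^{-1}$ to $\supp\iota$ is invertible with $\|m^{\pm1}\|\le C_0$, where $C_0=\|f\|_1\|f^{-1}\|_1$. Write $m=D+N$, where $D$ is the block diagonal part with respect to the pairs. We have $k_1k_0^{-1}=1+(k_1-k_0)\pi_T(f^{-1})$, and the row of $k_1-k_0$ at $y$ is supported on $\{T_iy,T_i\iota y\}$. By separation, the terms of $f^{-1}$ of word length less than $L$ do not contribute to $N$. By taking $L$ large we can therefore make $\|N\|$ as small as we please, uniformly in $T$ and $\iota$. In particular we may assume that $\|D^{-1}\|\le2C_0$.

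Let $P_+$ be the contractive projection onto the strictly upper block triangular part. The map $u\mapsto-D^{-1}P_+(N(1+u))$ is a contraction, and its fixed point $u$ is strictly upper triangular and satisfies $P_+(m(1+u))=0$. Hence
\begin{equation}\label{E-LU}
m(1+u)=\Delta+v ,
\end{equation}
where $\Delta$ is block diagonal, $v$ is strictly lower triangular, $\|\Delta^{\pm1}\|\le4C_0$, and $\|u\|$ and $\|v\|$ are as small as we please. If $x$ is a strictly triangular kernel of norm less than one then all of its powers have zero trace, so that $\Det(1+x)=1$. Also $k_1k_0^{-1}$ is the product of $m\oplus1$ and a kernel of the form $1+x$ with $x^2=0$ and $\tr x=0$. We deduce that
\begin{equation}\label{E-det}
h(T')-h(T)=\int_S\log|\det\Delta_b|\,d\mu .
\end{equation}

Set $(\Delta_0,v_0)=(1,u)$ and $(\Delta_1,v_1)=(\Delta,v)$. Define $p=k_0^{-1}(1+u)$, acting on bounded functions supported on $\supp\iota$. By \eqref{E-LU} we have $k_ip=\Delta_i+v_i$ for $i=0,1$. Write $X_0=X(T)$ and $X_1=X(T')$. Let $\Omega$ be the extension of $Z$ whose fibre at $z$ is the compact group of all $w:Gz\to\Tb^n$ such that $k_0w$, or equivalently $k_1w$, vanishes outside of $\supp\iota$. Let $R_i$ be the product over the pairs $b$ of the parallelepipeds $R_{i,b}=\Delta_{i,b}^{-1}[0,1)^d$, with the uniform product measure. We will show that for $i=0,1$ the equivariant map defined fibrewise by
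\[
\Psi_i:X_i\times R_i\to\Omega,\qquad\Psi_i(x,r)=x+pr ,
\]
is an isomorphism.

To see that $\Psi_i$ preserves the measure, let $\chi$ be a character of $(\Tb^n)^{Gz}$ which is nontrivial on the fibre of $\Omega$. If $\chi$ is nontrivial on the fibre of $X_i$ then $\chi\circ\Psi_i$ has integral zero. Otherwise $\chi$ is given by $ck_i$ for a finitely supported integer row vector $c$, which must be nonzero somewhere on $\supp\iota$. Then $\chi(x+pr)=\exp(2\pi\sqrt{-1}\,c(\Delta_i+v_i)r)$. Among the pairs with $c_b\ne0$ let $b$ be the first if $i=0$ and the last if $i=1$. By triangularity the coefficient of $r_b$ in the exponent is $c_b\Delta_{i,b}$, and so the integral over $r_b$ vanishes.

Now let $i,j\in\{0,1\}$ and $w=\Psi_i(x,r)$, and let us determine the representations $w=\Psi_j(\tilde x,\tilde r)$. Write $\theta$ for the restriction of $\{k_jx\}$ to $\supp\iota$. A bounded $\tilde r$ has the property that $w-p\tilde r$ lies in $X_j$ if and only if
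\[
n=\theta+(\Delta_j+v_j)(r-\tilde r)
\]
has integer entries. The kernel $\hat v=v_j(\Delta_j+v_j)^{-1}$ is small and strictly triangular, and $\Delta_j(\Delta_j+v_j)^{-1}=1-\hat v$. Thus
\[
\Delta_j\tilde r=\Delta_jr+(1-\hat v)\theta+\hat vn-n ,
\]
and so the representations correspond bijectively to the bounded solutions of
\begin{equation}\label{E-application}
n=\big\lfloor\Delta_j\Delta_i^{-1}(\Delta_ir)+(1-\hat v)\theta+\hat vn\big\rfloor .
\end{equation}
The vectors $\Delta_{i,b}r_b$ are independent and uniform on $[0,1)^d$. Hence \eqref{E-application} is a system of the form \eqref{E-round} over the base $X_i$, with the order reversed when $j=0$. If $L$ is large enough, as a function of $f$ alone, then Lemma~\ref{L-rounding} applies with $C=4C_0$. For $j=i$ its uniqueness statement shows that $\Psi_i$ is injective on a conull set, and hence is an isomorphism.

We can now write almost every $w\in\Omega$ uniquely as $\Psi_0(x_0,r_0)=\Psi_1(x_1,r_1)$. Set $\delta=r_0-r_1$. Since $x_1=x_0+p\delta$, the factor $E$ of $\Omega$ generated by $X_0$ and $\delta$ is the same as the one generated by $X_1$ and $\delta$. For $j\ne i$ the solution $n$ of \eqref{E-application} and $\delta$ determine each other over $X_i$, so that $E$ is the factor appearing in Lemma~\ref{L-rounding} in both cases. Write $V_b$ for the volume of $R_{0,b}\cap(R_{1,b}+\delta_b)$. The set $P_b$ has volume $V_b$ when $i=0$ and $|\det\Delta_b|V_b$ when $i=1$. We thus obtain isomorphisms $X_i\times B_{\alpha_i}\cong E\times B_{\beta_i}$ with $\alpha_i,\beta_i\le C'\mu(S)$ and
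\[
\alpha_0-\beta_0=-\int_S\log V_b\,d\mu,\qquad
\alpha_1-\beta_1=-\int_S\log\big(|\det\Delta_b|V_b\big)\,d\mu .
\]
Consequently $X_0\times B_{\alpha_0+\beta_1}\cong X_1\times B_{\alpha_1+\beta_0}$, and by \eqref{E-det} the two subscripts differ by $h(T')-h(T)$.
\end{proof}

\section{Passage to finite orbits}\label{S-finite}

We keep the notation of the previous section. Say that a tuple in $[\cR]$, of any length, is \emph{$(K,\delta)$-free} if the fixed point set of every nonempty reduced word of length at most $K$ in its entries has measure at most $\delta$.

\begin{lemma}\label{L-determinant}
For every $\eps>0$ there are $K\in\Nb$ and $\delta>0$ such that $|h(T)-\log\Det f|\le\eps$ for all $(K,\delta)$-free $r$-tuples $T$.
\end{lemma}

\begin{proof}
For every $T$ the spectrum of $k_T^*k_T$ lies in the interval $[\|f^{-1}\|_1^{-2},\|f\|_1^2]$. Approximating the logarithm uniformly on this interval, we find a polynomial $q$ such that $h(T)$ is within $\eps/3$ of $\tr\pi_T(q(f^*f))$ for all $T$. This trace is a fixed finite linear combination of the measures of the fixed point sets of reduced words in $T$. For suitable $K$ and $\delta$ it is therefore within $\eps/3$ of its value at the standard tuple.
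\end{proof}

\begin{lemma}\label{L-path}
Let $K,L\in\Nb$ and $\delta>0$. Then there is a finite sequence $T^0,\dots,T^J$ of $(K,\delta)$-free $r$-tuples such that $T^0$ is the standard tuple, $T^J$ generates a relation with finite orbits, and each $T^{j+1}$ is an $L$-separated switching of $T^j$ along an involution whose support has measure at most $\delta$.
\end{lemma}

\begin{proof}
Let $T$ be the standard tuple and let $0<\gamma\le\delta$, to be specified. We first construct an $r$-tuple $T'$ with finite orbits such that the $2r$-tuple $(T,T')$ is $(K,\gamma)$-free.

Let $M\geq K$ be a large integer. Since free groups are residually finite, there is a finite group $Q$ with generators $\alpha,\beta_1,\dots,\beta_r$ which satisfy no nontrivial relation of length at most $M$. Take a Rokhlin tower for $T_1$ of height $|Q|$ whose complement has measure less than $1/M$. Label its levels by the elements of $Q$, listing each coset of $\langle\alpha\rangle$ consecutively in the order $q,\alpha q,\alpha^2q,\dots$. Let $Q$ act on each column of the tower by left multiplication of the labels, and trivially outside of the tower. Then $T_1$ agrees with $\alpha$ off a set of measure at most $2/M$. Let $T_i'$ be the transformation defined by $\beta_i$.

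A nonempty reduced word of length at most $K$ in $T_1,T_1',\dots,T_r'$ moves each point within its $T_1$-orbit, and it fixes a set of measure at most $(2K+1)/M$. A general reduced word in $(T,T')$ is made up of maximal subwords of this kind and of letters $T_i^{\pm1}$ with $i\ge2$. Apply it to a point $y$. If none of the maximal subwords fixes the point to which it is applied, then each of them acts there as a nonzero power of $T_1$. The result is then the image of $y$ under a nonempty reduced word in $T$, and so is different from $y$. Thus $(T,T')$ is $(K,\gamma)$-free if $K(2K+1)/M\le\gamma$.

We now pass from $T$ to $T'$ one entry at a time. Set $\rho=T_i^{-1}T_i'$. By the Rokhlin lemma there is a $\tilde\rho\in[\cR]$ with finite orbits which agrees with $\rho$ off a set of measure at most $\gamma$. Partition $Z$ into finitely many $\tilde\rho$-invariant sets of measure at most $\gamma$, and let $\rho_1,\dots,\rho_l$ be the restrictions of $\tilde\rho$ to these sets, extended by the identity. Then
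\[
T_i'=T_i\,\rho_1\cdots\rho_l\,(\tilde\rho^{-1}\rho) ,
\]
where each factor after $T_i$ has a support of measure at most $\gamma$. The full group of an ergodic relation is simple \cite[Section 4]{Kec10} and hence is generated by involutions. Applying this to the restriction of $\cR$ to the support of each factor, we write that factor as a product of involutions supported in the same set.

Consider one of these involutions $\iota$ along with the tuple to which it is to be applied. Together they generate a graph of bounded degree. We can thus colour the pairs of $\iota$ measurably with finitely many colours so that distinct pairs of the same colour are at distance greater than $2L$ in this graph \cite{KST99}. Switching the colour classes one after the other replaces the switching along $\iota$ by a finite sequence of $L$-separated switchings.

In every tuple $\tilde T$ so obtained, each entry $\tilde T_i$ agrees with either $T_i$ or $T_i'$ at every point outside of a set of measure $2\gamma$. So outside of a set of measure $2K\gamma$, a reduced word of length at most $K$ in $\tilde T$ agrees at each point with one of at most $2^K$ reduced words of the same length in $(T,T')$. Hence $\tilde T$ is $(K,\delta)$-free provided that $(2K+2^K)\gamma\le\delta$.
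\end{proof}

\begin{theorem}\label{T-small}
Let $f\in M_n(\Zb G)$ be invertible in $M_n(\ell^1(G))$. Then
\[
X_f\times B_t\cong B_{\log\Det f+t}
\]
for every $t>0$.
\end{theorem}

\begin{proof}
Set $h=\log\Det f$ and $c=t/2$, and take $Z=B_c$. By Lemmas~\ref{L-switch}, \ref{L-determinant}, and \ref{L-path} there are tuples $T^0,\dots,T^J$, the first standard and the last with finite orbits, such that $|h(T^j)-h|\le c/2$ for all $j$ and
\[
X(T^j)\times B_{\sigma_j}\cong X(T^{j+1})\times B_{\sigma_j'}
\]
for $j<J$, where $\sigma_j\le c/2$ and $\sigma_j-\sigma_j'=h(T^{j+1})-h(T^j)$. The numbers $c_j=c+h-h(T^j)$ satisfy $c_j\ge\sigma_j$ and $c_j-\sigma_j+\sigma_j'=c_{j+1}$. Multiplying the above isomorphism by $B_{c_j-\sigma_j}$ therefore gives $X(T^j)\times B_{c_j}\cong X(T^{j+1})\times B_{c_{j+1}}$. Hence
\[
X_f\times B_t\cong X(T^0)\times B_c\cong X(T^J)\times B_{c_J} .
\]

The kernel $k_{T^J}$ is the direct sum of invertible integer matrices $k_O$, one for each orbit $O$ of $T^J$. A fibre of $X(T^J)$ is accordingly a product of finite groups of order $|\det k_O|$, with the product of the uniform measures. Choose a point of each $O$ measurably and record at that point the coordinate in the corresponding group. This produces a function as in Lemma~\ref{L-independent} whose conditional entropy is the integral of $|O|^{-1}\log|\det k_O|$, which is $h(T^J)$. Thus $X(T^J)\cong Z\times B_{h(T^J)}$, and so $X_f\times B_t\cong B_{c+h(T^J)+c_J}=B_{h+t}$.
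\end{proof}

The formula \eqref{E-factor}, with $f$ in place of $k_T$, exhibits $X_f$ as a factor of a Bernoulli action. Every nontrivial factor of a Bernoulli action of $G$ is free, since each element other than $e$ acts on it ergodically.

\begin{corollary}\label{C-Rokhlin}
Let $f\in M_n(\Zb G)$ be invertible in $M_n(\ell^1(G))$. Then the Rokhlin entropy of $X_f$ is equal to $\log\Det f$, and hence to its sofic entropy with respect to every sofic approximation sequence.
\end{corollary}

\begin{proof}
The sofic entropy is $\log\Det f$ \cite{Hay16}, and it is a lower bound for the Rokhlin entropy \cite{Bow10}. For the reverse inequality we may assume that $X_f$ is nontrivial and hence free. By Corollary~1.3 of \cite{Sew16}, the Rokhlin entropy of a free action $X$ is equal to the Rokhlin entropy of $X\times B_t$ relative to $B_t$. By Theorem~\ref{T-small} the latter is at most $\log\Det f+t$ when $X=X_f$, and $t$ is arbitrary.
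\end{proof}

\section{Products}\label{S-products}

In order to apply Theorem~\ref{T-small} to a product we need one of the factors to contain some randomness that can be split off. We obtain this by adding and subtracting a homoclinic point at a sparse set of sites. As this point will typically have infinite support, the issue is to choose the sites in a way that is exactly invariant under these operations.

\begin{lemma}\label{L-direct}
Let $f\in M_n(\Zb G)$ be invertible in $M_n(\ell^1(G))$ and suppose that $X_f$ is nontrivial. Then $X_f\cong Y\times B_t$ for some action $Y$ and some $t>0$.
\end{lemma}

\begin{proof}
Write $|\cdot|$ for the distance to zero in $\Tb^n$. The columns of $f^{-1}$, reduced modulo one, lie in $X_f$. They are not all zero, for otherwise $f$ would be invertible over $\Zb G$ and $X_f$ would be trivial. Translating one of them, we obtain a $p\in X_f$ with $p(e)\ne0$ and $\|p\|:=\sum_g|p(g)|<\infty$.

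Set $\delta=|p(e)|/20$. Take a finite set $E\subseteq G$ containing $e$ such that $\sum_{g\notin E}|p(g)|<\delta/2$, and an $M\ge2$ such that $\|p\|/M<\delta/2$. Let $c=s_1^ls_2$, with $l$ large enough that $\langle c\rangle\cap E=\{e\}$. Since $c$ belongs to a free basis, the subgroup $\langle c\rangle$ is malnormal. Set $w_j=c^{2^j}$ for $j=1,\dots,M$, and for $x\in X_f$ define
\[
\rho(x)=\frac1M\sum_{j=1}^M|x(w_j)| .
\]
Let $K$ be a finite symmetric subset of $G$ which contains $E$ and the elements $a^{-1}w_jw_i^{-1}a$ for all $a\in E$ and all $i,j$. Call a set $A\subseteq G$ \emph{separated} if $g'g^{-1}\notin K$ for all distinct $g,g'\in A$.

Suppose that $A$ is separated and $y=\sum_{g\in A}n_g\,g^{-1}p$ with $n_g\in\{0,\pm1\}$, so that $y(h)=\sum_{g\in A}n_gp(hg^{-1})$. We claim that
\begin{equation}\label{E-perturb}
\rho(hy)<\delta\ \text{ for all }h\in G,\qquad|y(g)-n_gp(e)|<\delta\ \text{ for all }g\in A .
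\end{equation}
The second inequality holds because $K\supseteq E$. For the first, note that for each $a\in E$ there is at most one $j$ with $a^{-1}w_jh\in A$. The values of $p$ on $E$ thus contribute at most $\|p\|/M$ to $\rho(hy)$, while the others contribute less than $\delta/2$.

Now define the continuous function
\[
\phi(x)=\rho(x)-\max_{h\in K\setminus\{e\}}\rho(hx) .
\]
Since $K$ is symmetric, the set $A(x)=\{g\in G:\phi(gx)>0\}$ is separated for every $x$. By \eqref{E-perturb}, adding a point $y$ as above to $x$ changes each $\phi(gx)$ by less than $2\delta$.

Consider the point $\xi=\sum_jw_j^{-1}p$, for which $(h\xi)(w_i)=\sum_jp(w_ihw_j^{-1})$. As $\langle c\rangle\cap E=\{e\}$, we have $\rho(\xi)>19\delta$. If $h\ne e$ and $a\in E$ then there is at most one pair $(i,j)$ with $h=w_i^{-1}aw_j$. For $a=e$ this is because a nonzero difference $2^j-2^i$ determines $i$ and $j$, and for $a\ne e$ it follows from malnormality. Hence $\rho(h\xi)<\delta$ for all $h\ne e$, and so $\phi(\xi)>18\delta$.

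Set
\[
O=\{x\in X_f:\phi(x)>6\delta\text{ and }|x(e)-\xi(e)|<3\delta\},\qquad O'=O+p .
\]
These sets are disjoint, and $\phi>4\delta$ on their union. For $g\in G$ let $\tau_g$ be the measure-preserving involution of $X_f$ which adds $g^{-1}p$ to $x$ if $gx\in O$, subtracts it if $gx\in O'$, and otherwise fixes $x$. By the \emph{class} of $x$ we mean its orbit under the group generated by the $\tau_g$.

We claim that every $x'$ in the class of $x$ can be written as
\[
x'=x+\sum_{g\in A(x)}n_g\,g^{-1}p
\]
with $n_g\in\{0,\pm1\}$, in such a way that $x(g)$ is within $4\delta$ of $\xi(e)$ when $n_g=1$ and within $4\delta$ of $\xi(e)+p(e)$ when $n_g=-1$. Indeed, suppose that $x'$ has this form and is moved by $\tau_g$. Then $\phi(gx')>4\delta$, and so $g\in A(x)$. If $n_g=0$ then the required condition on $x(g)$ follows from \eqref{E-perturb}. If $n_g=1$ then $x'(g)$ is within $5\delta$ of $\xi(e)+p(e)$, so that $gx'\notin O$ and $\tau_g$ returns $n_g$ to zero. The case $n_g=-1$ is similar, and the claim follows by induction.

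Let $S(x)$ be the set of all $g$ such that $gx'\in O\cup O'$ for every $x'$ in the class of $x$. This set is separated, is constant on classes, and depends on $x$ measurably and equivariantly. Suppose that $\phi(x)>10\delta$ and $|x(e)-\xi(e)|<\delta$. Then for every $x'$ in the class of $x$ we have $n_e\in\{0,1\}$ and, by \eqref{E-perturb}, $x'-n_ep\in O$. Thus $e\in S(x)$ for all $x$ in a neighbourhood of $\xi$. The probability $\kappa$ that $e\in S(x)$ is therefore positive, and it is less than one by separation.

For $g\in S(x)$ let $\eps_g(x)$ be $0$ if $gx\in O$ and $1$ if $gx\in O'$. Let $Y$ be the factor generated by $S(x)$ and the point
\[
x^\circ=x-\sum_{g\in S(x)}\eps_g(x)\,g^{-1}p .
\]
Then $X_f$ is generated over $Y$ by the $\eps_g$. On the set where $g\in S(x)$, the involution $\tau_g$ changes $\eps_g$. It preserves $\eps_{g'}$ for every other $g'\in S(x)$, since it moves $x(g')$ by less than $\delta$, and so it preserves $x^\circ$. The conditional distribution of $(\eps_g)_{g\in S(x)}$ given $Y$ is thus invariant under changing any one coordinate, and hence is the uniform product measure. As a nontrivial factor of a Bernoulli action, $Y$ is free and ergodic. Lemma~\ref{L-independent} now gives $X_f\cong Y\times B_{\kappa\log2}$.
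\end{proof}

\begin{theorem}\label{T-product}
\begin{enumerate}
\item[(i)] Let $f$ and $g$ be square matrices over $\Zb G$ which are invertible over $\ell^1(G)$ but not over $\Zb G$. Then $X_f\times X_g$ is Bernoulli with base entropy $\log\Det f+\log\Det g$.
\item[(ii)] Let $f\in M_n(\Zb G)$ be invertible in $M_n(\ell^1(G))$, and suppose that $f$ is a product of two nonunits of $M_n(\Zb G)$. Then $X_f$ is Bernoulli with base entropy $\log\Det f$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Write $h_f=\log\Det f$ and $h_g=\log\Det g$. Some column of $f^{-1}$ is nonzero modulo one, so that $X_f$ is nontrivial, and the same is true of $X_g$. A nontrivial factor of a Bernoulli action has positive sofic entropy \cite{Ker14}, and so $h_f>0$. By Lemma~\ref{L-direct} we can write $X_g\cong Y\times B_t$ with $t>0$. Applying Theorem~\ref{T-small} first to $f$ and then to $g$, we obtain
\[
X_f\times X_g\cong(X_f\times B_t)\times Y\cong B_{h_f}\times B_t\times Y\cong B_{h_f}\times X_g\cong B_{h_f+h_g} .
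\]

(ii) Write $f=g_1g_2$ with $g_1$ and $g_2$ nonunits. Each of them has a one-sided inverse in $M_n(\ell^1(G))$, and this inverse is two-sided since $M_n(\ell^1(G))$ is a subalgebra of a finite von Neumann algebra. Multiplication by $g_2$ is an equivariant continuous homomorphism from $X_f$ to $X_{g_1}$ with kernel $X_{g_2}$, and it has the equivariant Borel section $y\mapsto g_2^{-1}\{y\}$. The map $(y,x)\mapsto g_2^{-1}\{y\}+x$ is therefore an isomorphism from $X_{g_1}\times X_{g_2}$ onto $X_f$. Since $\Det f=\Det g_1\Det g_2$, the result follows from (i).
\end{proof}

\end{document}
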